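\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ara}{\operatorname{ara}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}

\title{On the arithmetic rank of Veronese embeddings}
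\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We determine the least number of equations which define a Veronese variety
  $v_d(\PP^n)\subset \PP^{N-1}$ as a set, for all $n$ and $d$ and in every
  characteristic. In characteristic zero and for $d\geq 2$ this number is $N-2$.
  The same holds for the Veronese re-embeddings of all flag varieties,
  Schubert varieties, and normal projective toric varieties, and for all isolated
  cyclic quotient singularities of embedding dimension $N$.
  The lower bound comes from the cohomology of the link.
  The equations are obtained by extending those of a tree of rational normal curves
  through a flag of linear sections.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and results}

This paper is concerned with the number of equations needed to define a
projective variety $X\subset \PP^{N-1}$ over an algebraically closed field $k$.
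The \textit{arithmetic rank} $\ara X$ is the least number of polynomials whose common zero set
is the affine cone over $X$ in $\Aff^N$. For non-empty $X$ one has
\begin{equation}
  N-1-\dim X \;\leq\; \ara X \;\leq\; N-1
  \label{eqn:GeneralBounds}
\end{equation}
by Krull's height theorem and a theorem of Eisenbud and Evans \cite{EE73}.
The exact value is known for few classical families. Bruns and Schw\"anzl
\cite{BS90} found it for the generic determinantal varieties, Barile \cite{Bar95}
for their symmetric and alternating analogues, and B\u adescu and Valla \cite{BV10}
for rational normal scrolls. More recent work treats nullcones \cite{JPSW25} and
generic residual intersections \cite{BPW26}.

One family missing from this list is that of the \textit{Veronese varieties}
\[
  v_d(\PP^n)\subset \PP^{N-1},\qquad N = \binom{n+d}{d}.
\]
They are set-theoretic complete intersections if $n=1$, see e.g.\ \cite{RV83}, or
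if $d$ is a power of $\chr k$, see \cite{Gat84} and \cite{Bar05}.
For $d=2$ they are symmetric determinantal varieties and are covered by \cite{Bar95}.
In the remaining cases with $d\geq 3$ they were known not to be set-theoretic complete
intersections (\cite{Bar05}, \cite{BV10}), but to our knowledge their arithmetic rank had not
been determined. Local cohomology does not improve (\ref{eqn:GeneralBounds}) here, because
the cohomological dimension of a Veronese ideal equals its height
(\cite{Ogu73}, \cite{Pan20}).

We solve this problem, and we do so for a considerably larger class of varieties.

\begin{theorem}
  \label{thm:Main}
  Let $X\subset \PP^{N-1}$ be a variety of positive dimension of one of the following kinds:
  \begin{enumerate}[(i)]
    \item a flag variety $G/P$, embedded by the complete linear system of an ample
      line bundle, or a Schubert variety in $G/P$, considered in its linear span;
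    \item a normal toric variety, embedded by a complete linear system in such a way that
      no torus invariant curve is a line.
  \end{enumerate}
  Then $X$ is the zero set of $N-2$ homogeneous polynomials. If, moreover,
  $\OO_X(1)$ is the $\ell$-th power of a line bundle for some prime $\ell\neq\chr k$, then
  \[
    \ara X = N-2.
  \]
\end{theorem}

\noindent
The condition on invariant curves in (ii) is automatic when $\OO_X(1)$ is an
$\ell$-th power. In characteristic zero the theorem therefore gives the arithmetic rank of
every flag variety and every normal projective toric variety, embedded by the complete linear system
of a very ample line bundle which is not primitive. This includes the Segre--Veronese varieties of
multidegree $(d_1,\dots,d_r)$ with $\gcd(d_1,\dots,d_r)>1$.
The lower bound also holds for inhomogeneous equations.
For projective space the answer is complete in all characteristics.

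\begin{corollary}
  \label{cor:Veronese}
  Let $n\geq 1$ and $d\geq 2$. Then
  \[
    \ara v_d(\PP^n) =
    \begin{cases}
      \binom{n+d}{d}-n-1 & \textnormal{ if $d$ is a power of $\chr k$,}\\[2pt]
      \binom{n+d}{d}-2 & \textnormal{ otherwise,}
    \end{cases}
  \]
  and this number is attained by homogeneous equations.
\end{corollary}

\noindent
The first values in characteristic zero are listed in Table \ref{tab:Veronese}.

\begin{table}[ht]
  \centering
  \begin{tabular}{|c|ccccc|}
    \hline
    $n\backslash d$ & 2 & 3 & 4 & 5 & 6\\
    \hline
    2 & 4 (3) & 8 (7) & 13 (12) & 19 (18) & 26 (25)\\
    3 & 8 (6) & 18 (16) & 33 (31) & 54 (52) & 82 (80)\\
    4 & 13 (10) & 33 (30) & 68 (65) & 124 (121) & 208 (205)\\
    5 & 19 (15) & 54 (50) & 124 (120) & 250 (246) & 460 (456)\\
    \hline
  \end{tabular}
  \medskip
  \caption{The arithmetic rank of $v_d(\PP^n)$ in characteristic zero, with the
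  codimension in parentheses}
  \label{tab:Veronese}
\end{table}

The cone over $v_d(\PP^n)$ is the quotient of $\Aff^{n+1}$ by the scalar action of the
group $\mu_d$ of $d$-th roots of unity. Our construction applies to all isolated cyclic quotient singularities.

\begin{theorem}
  \label{thm:Quotient}
  Let $n,d\geq 2$ with $d$ invertible in $k$, and let $\mu_d$ act linearly on $\Aff^n$ and
  freely on $\Aff^n\setminus\{0\}$. Embed $V=\Aff^n/\mu_d$ into $\Aff^N$ by the minimal
  set of monomial generators of the invariant ring. Then $V$ can be defined by $N-2$
  equations, and not by fewer.
\end{theorem}

The lower bounds follow by the cohomological method of \cite{BS90} and \cite{Bar95}:
the links of the cones in question have non-trivial cyclic coverings.
The main work lies in the upper bounds. It rests on Lemma \ref{lem:Extension}, which says that
if a hyperplane section and its complement can each be defined by $s$ equations, then
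$s+1$ equations suffice for the whole variety. We apply this lemma along a flag of linear sections.
A generic flag is of no use, since its sections eventually become finite sets.
Instead we choose a flag whose smallest section is a tree of rational normal curves, and in which
every further section adds either nothing or an affine piece of dimension at least two.
The proofs of Theorem \ref{thm:Main}, Corollary \ref{cor:Veronese}, and
Theorem \ref{thm:Quotient} are assembled in Section \ref{sec:Implications}.

\begin{remark}
  \label{rem:Primitive}
  For primitive line bundles the bound $N-2$ need not be attained. For instance, the Segre variety
  $\PP^a\times\PP^b$ with $a,b\geq 1$ has arithmetic rank $N-3$ by \cite{BS90}. For every flag variety of Picard number
  at least two, embedded as in Theorem \ref{thm:Main}, our results give
  \begin{equation}
    N-3\leq \ara X\leq N-2.
    \label{eqn:PrimitiveRange}
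  \end{equation}
  We do not decide between these two values in the primitive case.
\end{remark}

\section{Hyperplane sections and links}

\subsection{Definitions}

All intersections and zero sets are taken set-theoretically. A closed subset of a variety
is \textit{cut out by $s$ equations} if it is the common zero set of $s$ regular functions.
The zero function is allowed, so a set which is cut out by $s$ equations is also cut out by any larger number.

A \textit{weighted cone} is a non-empty closed subset $V\subset\Aff^N$ which is stable under an action
\[
  t\cdot(x_1,\dots,x_N) = (t^{w_1}x_1,\dots,t^{w_N}x_N),\qquad t\in k^*,
\]
with positive integer weights $w_i$. It contains the origin, its ideal is graded, and its
irreducible components are again weighted cones. If all weights equal $1$, we speak of a \textit{cone}.
We write $V^\circ = V\setminus\{0\}$. Over the complex numbers this space is homotopy equivalent to
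the real link of $V$ at the origin.

\subsection{Extending equations from a hyperplane}

Barile \cite{Bar07} and Barile and Terai \cite{BT08} used the determinant of a square linear system
as an additional equation in order to attach a cone to a simplicial complex.
We use the same device for arbitrary algebraic sets.

\begin{lemma}
  \label{lem:Extension}
  Let $V\subset\Aff^N$ be closed, $x$ a non-zero linear form, and $H=\{x=0\}$. Suppose that
  \begin{enumerate}[(1)]
    \item $V\cap H$ is cut out in $H$ by $s$ equations, and
    \item $V\setminus H$ is cut out in $\Aff^N\setminus H$ by $s$ equations.
  \end{enumerate}
  Then $V$ is cut out in $\Aff^N$ by $s+1$ equations.

  If $V$ is a cone, then (2) holds if and only if $V\cap\{x=1\}$ is cut out in $\{x=1\}$ by $s$ equations.
  If in addition the equations in (1) are homogeneous, then the $s+1$ equations can be
  chosen homogeneous.
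\end{lemma}

\begin{proof}
  Let $I$ be the ideal of $V$. By the Nullstellensatz, a power of each equation in (1) lifts to an element
  of $I$. We thus obtain $f_1,\dots,f_s\in I$ whose zero set in $H$ is $V\cap H$. Multiplying the equations in (2)
  by a high power of $x$ gives $h_1,\dots,h_s\in I$ whose zero set outside $H$ is $V\setminus H$.

  Each $xf_i$ vanishes on the zero set of $h_1,\dots,h_s$. For all large $q$ we can therefore write
  $(xf_i)^q=\sum_j c_{ij}h_j$ with polynomials $c_{ij}$. The $s\times s$ matrix $B=(f_ic_{ij})$ has its entries in $I$
  and satisfies
  \[
    x^qf_i^{q+1}=\sum_{j=1}^s B_{ij}h_j.
  \]
  For an integer $m\geq 1$ we set
  \begin{equation}
    g_i = f_i^{q+1}+x^mh_i \quad (1\leq i\leq s),\qquad
    g_0=\det\left(B+x^{q+m}\one\right)-x^{s(q+m)}.
    \label{eqn:NewEquations}
  \end{equation}
  All of these polynomials lie in $I$. For $g_0$ this holds because $B\equiv 0$ modulo $I$.

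  Let $p$ be a common zero of $g_0,\dots,g_s$. If $x(p)=0$, then all $f_i(p)$ vanish, and so $p\in V$.
  Suppose that $x(p)\neq 0$. Then $g_0(p)=0$ shows that $B+x^{q+m}\one$ is invertible at $p$. From
  \[
    \left(B+x^{q+m}\one\right)\cdot(h_1,\dots,h_s)^T = x^q\cdot(g_1,\dots,g_s)^T
  \]
  we conclude that all $h_i(p)$ vanish, and again $p\in V$.

  Now let $V$ be a cone. The two forms of (2) are obtained from each other by restriction and homogenization.
  In particular we may take the $h_i$ homogeneous and, after multiplying by powers of $x$, of one
  degree $e$. If the equations in (1) are homogeneous, we may take the $f_i$ homogeneous and, after passing to
  powers, of one degree $e'>0$. Choose $q$ so large that $m=(q+1)e'-e$ is positive, and choose the $c_{ij}$ homogeneous.
  Then every entry of $B$ has degree $q+m$, and the polynomials (\ref{eqn:NewEquations}) are homogeneous.
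\end{proof}

\subsection{Weighted cones containing an axis}

We shall need the projective theorem of Eisenbud and Evans \cite{EE73} in a weighted form.
Their argument carries over, and we include it for completeness.

\begin{lemma}
  \label{lem:Axis}
  A weighted cone $Z\subset\Aff^{m-1}\times\Aff^1$ which contains $\{0\}\times\Aff^1$ is cut out by $m-1$ equations.
\end{lemma}

\begin{proof}
  Let $I$ be the ideal of $Z$ and $y$ the last coordinate. We show by induction on $\dim Y$ that for every weighted cone
  $Y\subset\Aff^{m-1}$ there are $\dim Y$ elements of $I$ whose common zeros in $Y\times\Aff^1$ lie in $Z$.
  The lemma is the case $Y=\Aff^{m-1}$. If $\dim Y=0$, then $Y=\{0\}$ and the claim is the hypothesis on $Z$.

  Let $\dim Y>0$, let $Y_1,\dots,Y_r$ be the irreducible components of $Y$, and let $I_i$ be the image of $I$ in $k[Y_i][y]$.
  If $I_i=0$, put $g_i=0$ and $Y_i'=\{0\}$. Otherwise choose $g_i\in I$ whose image is a non-zero element of $I_i$ of
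  least degree in $y$. Since the ideals are graded, $g_i$ can be taken weighted homogeneous. After multiplying by a weighted homogeneous
  function on $\Aff^{m-1}$ which vanishes on all components of $Y$ except $Y_i$, we may also assume that $g_i$ vanishes on
  $Y_j\times\Aff^1$ for $j\neq i$. Let $c_i\in k[Y_i]$ be the leading coefficient of the image of $g_i$ and put
  $Y_i'=\{p\in Y_i : c_i(p)=0\}\cup\{0\}$. Division with remainder shows that $g_i$ generates $I_i$ once $c_i$ is inverted.

  The union $Y'$ of the $Y_i'$ is a weighted cone of dimension less than $\dim Y$, and the zeros of $g_1+\dots+g_r$ in
  $(Y\setminus Y')\times\Aff^1$ lie in $Z$. We conclude by applying the induction hypothesis to $Y'$.
\end{proof}

\subsection{The cohomology of the link}

In this subsection, cohomology means \'etale cohomology with coefficients in $\ZZ/\ell$
for a prime $\ell\neq\chr k$. Tate twists are omitted. Besides Poincar\'e duality we use two standard facts.
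First, an affine variety of dimension $N$ has no cohomology in degrees greater than $N$,
see \cite[Theorem VI.7.2]{Mil80}. Second, for a weighted cone $V$ the natural maps
\begin{equation}
  H^i(V)\to H^i(\{0\})\quad\textnormal{and}\quad H^i_{\{0\}}(V)\to H^i_c(V)
  \label{eqn:Contraction}
\end{equation}
are isomorphisms for all $i$, see \cite{Spr84} and \cite{Bra03}. The following is the
criterion of \cite{BS90}, expressed in terms of the link.

\begin{lemma}
  \label{lem:Link}
  Let $V\subset\Aff^N$ be a weighted cone which is cut out by $s$ equations. If $H^j(V^\circ)\neq 0$ for some $j\geq 1$,
  then $s\geq N-j-1$.
\end{lemma}

\begin{proof}
  The complement $U=\Aff^N\setminus V$ is a union of $s$ affine open sets. The Mayer--Vietoris sequence gives $H^i(U)=0$
  for $i\geq N+s$, and duality gives $H^i_c(U)=0$ for $i\leq N-s$. Suppose that $j\leq N-s-2$. Then the outer terms of the exact sequence
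  \[
    H^{j+1}_c(\Aff^N)\to H^{j+1}_c(V)\to H^{j+2}_c(U)
  \]
  vanish. By (\ref{eqn:Contraction}) we obtain
  $H^j(V^\circ)\cong H^{j+1}_{\{0\}}(V)\cong H_c^{j+1}(V)=0$, a contradiction.
\end{proof}

\section{Trees of toric surfaces}

In this section we construct the equations from which the inductions of the next two sections start.

\subsection{Toric notation}

We refer to \cite{CLS11} for the following facts. Let $M$ be a lattice and $\cA\subset M\setminus\{0\}$ a finite set
which spans a pointed cone $\sigma\subset M\otimes\RR$. We write $\chi^a$ for the monomial with exponent $a\in M$, and
$\Aff^{\cA}$ for the affine space with coordinates $x_a$, $a\in\cA$. The substitution $x_a\mapsto\chi^a$ defines the toric variety
\[
  V_{\cA}=\Spec k[\NN\cA]\subset\Aff^{\cA}.
\]
It is a weighted cone. Its orbits under the torus $\Hom(M,k^*)$ correspond to the faces $F$ of $\sigma$: the orbit $O_F$ consists of the
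points of $V_{\cA}$ at which $x_a\neq 0$ holds exactly for $a\in F$. Its closure is $V_{\cA\cap F}$.
For a subset $\cB\subset\cA$ we regard $\Aff^{\cB}$ as a coordinate subspace of $\Aff^{\cA}$. Then
\begin{equation}
  V_{\cA}\cap\Aff^{\cB}=\bigcup_{F\,:\,\cA\cap F\subset\cB}O_F.
  \label{eqn:CoordinateSections}
\end{equation}
We put $M_F=M\cap\RR F$. The \textit{Hilbert basis} of $M\cap F$ is its minimal set of semigroup generators.

If $\sigma$ has dimension two and $\cA$ is the Hilbert basis of $M\cap\sigma$, we call $V_{\cA}\subset\Aff^{\cA}$ a
\textit{normal toric surface}. We list $\cA$ as $a_0,\dots,a_r$ in angular order. Any two consecutive elements then form a basis of $M_\sigma$.
The coordinates belonging to $a_0$ and $a_r$ are the \textit{outer} ones, and the others are \textit{inner}.
The surface contains the two outer coordinate axes, and all inner coordinates vanish wherever one of the outer ones does.
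The cones over rational normal curves are examples.

\subsection{A single surface}

For rational normal curves the following is classical, and the proof uses the same kind of binomial expansion as the
constructions for monomial curves in \cite{RV83}.

\begin{lemma}
  \label{lem:Surface}
  A normal toric surface in $\Aff^{r+1}$ is cut out by $r-1$ equations. If it is a cone, they can be chosen homogeneous.
\end{lemma}

\begin{proof}
  Write $x_i=x_{a_i}$. For $1\leq i\leq r$ let $\sigma_i$ be the cone spanned by $a_0$ and $a_i$, and let $S_i\subset\Aff^{i+1}$ be the toric
  variety of $\{a_0,\dots,a_i\}$. These elements generate $M\cap\sigma_i$, so that $k[S_i]=k[M\cap\sigma_i]$. As $S_1=\Aff^2$, it
  suffices to cut out $S_{i+1}$ in $S_i\times\Aff^1$ by one equation for $1\leq i<r$.

  Choose positive integers $e,p,q$ with $e\,a_i=p\,a_0+q\,a_{i+1}$. The lattice points $p\,a_0+j\,a_{i+1}$ with $0\leq j\leq q$ lie in $\sigma_i$,
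  and only the last of them lies on the ray through $a_i$. Hence
  \[
    \Phi=\sum_{j=0}^q(-1)^j\binom{q}{j}\,\chi^{p\,a_0+j\,a_{i+1}}\,x_{i+1}^{q-j}
  \]
  is a regular function on $S_i\times\Aff^1$. On the open set $\{x_0\neq 0\}$ of $S_i$ the function
  $\chi^{a_{i+1}}=\chi^{p\,a_0+a_{i+1}}/x_0^p$ is regular, $S_{i+1}$ is its graph, and
  \[
    \Phi=x_0^p\,(x_{i+1}-\chi^{a_{i+1}})^q.
  \]
  The set $S_i\cap\{x_0=0\}$ is the $x_i$-axis, and over it we have $\Phi=(-1)^qx_i^e$. The zeros of $\Phi$ with $x_0=0$ therefore form the
  $x_{i+1}$-axis, which is $S_{i+1}\cap\{x_0=0\}$. Thus $\Phi$ cuts out $S_{i+1}$.

  Finally, $\Phi$ is homogeneous for the grading by $M$, and it has a lift to the polynomial ring with the same property. If the surface is a cone,
  this grading refines the standard one.
\end{proof}

\subsection{Gluing along a tree}

Let $T$ be a tree with $n\geq 2$ vertices, and let $\Aff^n$ have one coordinate $x_u$ for each vertex $u$.
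We denote by $\Gamma_T\subset\Aff^n$ the union of the coordinate planes which belong to the edges of $T$.
It is known to be a set-theoretic complete intersection, see \cite{Mor07} and \cite{BT08}.
We recall a short inductive proof which gives homogeneous equations.

\begin{lemma}
  \label{lem:Planes}
  The set $\Gamma_T$ is cut out by $n-2$ quadratic forms.
\end{lemma}

\begin{proof}
  We construct forms $q_1,\dots,q_{n-2}$ with an additional property: for every edge, the coordinates not belonging to it
  can be listed as $h_1,\dots,h_{n-2}$ such that $q_i\in\langle h_1,\dots,h_i\rangle$ for all $i$. For $n=2$ there is nothing to do.

  Let $T'$ arise from $T$ by attaching a leaf with coordinate $z$ to the vertex $u$. Choose an edge $\{u,v\}$ of $T$, let $h_1,\dots,h_{n-2}$ be its list, and
  put $h_{n-1}=x_v$. We define
  \[
    q_1'=z\,h_1,\qquad q'_{i+1}=q_i+z\,h_{i+1}\quad(1\leq i\leq n-2).
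  \]
  On $\{z=0\}$ these forms cut out $\Gamma_T$. On $\{z\neq 0\}$ one sees successively that they vanish if and only if
  $h_1=\dots=h_{n-1}=0$, which describes the plane of the new edge. Hence they cut out $\Gamma_{T'}$.
  For the new edge we take the list $h_1,\dots,h_{n-1}$. For an edge of $T$ we put $z$ in front of its old list.
\end{proof}

\begin{definition}
  Suppose that for every edge $e=\{u,v\}$ of $T$ we are given a normal toric surface $S_e$ with outer coordinates $x_u$ and $x_v$,
  and with inner coordinates of its own. Let $\Aff^N$ be the space with all of these coordinates, and place each $S_e$ in its coordinate subspace.
  We call $\bigcup_eS_e\subset\Aff^N$ a \textit{tree of toric surfaces}.
\end{definition}

\begin{proposition}
  \label{prp:Tree}
  A tree of toric surfaces in $\Aff^N$ is cut out by $N-2$ equations. If all the surfaces are cones, the equations can be chosen homogeneous.
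\end{proposition}

\begin{proof}
  Lemma \ref{lem:Surface} provides one equation for each of the $N-n$ inner coordinates. We add the $n-2$ quadrics of Lemma \ref{lem:Planes}
  in the outer coordinates.

  A point of $S_e$ satisfies the quadrics. Its projection to the coordinate space of another edge $e'$ lies on an outer axis, and hence on $S_{e'}$.
  So it satisfies all the equations. Conversely, at a common zero the non-zero outer coordinates belong to a single edge $e$.
  Every other edge has an outer coordinate which vanishes, so all of its inner coordinates vanish too. The point therefore lies on $S_e$.
\end{proof}

\section{Equations of toric varieties}

Let $\cA\subset M$ and $\sigma$ be as above, with $\dim\sigma\geq 2$. The aim of this section is the following result.

\begin{proposition}
  \label{prp:Toric}
  Suppose that
  \begin{enumerate}[(a)]
    \item for every two-dimensional face $E$ of $\sigma$, the set $\cA\cap E$ is the Hilbert basis of $M\cap E$ and has at least three elements;
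    \item for all faces $E\subset F$ of dimensions two and three, some element of $\cA\cap F$ generates $M_F/M_E\cong\ZZ$.
  \end{enumerate}
  Then $V_{\cA}$ is cut out by $|\cA|-2$ equations. If it is a cone, they can be chosen homogeneous.
\end{proposition}

\subsection{Ordering the edges of a polytope}

The order in which we shall restore the coordinates comes from a standard sweeping argument, cf.\ \cite{Zie95}.

\begin{lemma}
  \label{lem:Edges}
  The graph of a convex polytope $Q$ of positive dimension has a spanning tree $T$ whose complementary edges can be ordered as $e_1,\dots,e_t$ in the following way:
  each $e_j$ lies on a two-dimensional face of $Q$ all of whose other edges belong to $T\cup\{e_1,\dots,e_{j-1}\}$.
\end{lemma}

\begin{proof}
  Choose a linear function $\varphi$ with distinct values on the vertices. Call an edge $\{u,v\}$ \textit{descending at} $v$ if $\varphi(u)<\varphi(v)$.
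  Every vertex $v$ except the lowest has a descending edge. We pick one for each such $v$, and these edges form a spanning tree $T$.

  Let $Q_v$ be the intersection of $Q$ with a hyperplane which separates $v$ from the other vertices. The vertices and edges of $Q_v$ correspond to the edges and
  two-dimensional faces of $Q$ through $v$. The descending edges at $v$ correspond to the vertices of $Q_v$ with $\varphi<\varphi(v)$.
  These span a connected subgraph of the graph of $Q_v$, because each of them is joined by a $\varphi$-decreasing path to the face of $Q_v$ on which $\varphi$ is minimal.
  We can therefore order the descending edges at $v$, beginning with the one in $T$, such that each later one spans a two-dimensional face together with an earlier one.
  On this polygon $\varphi$ attains its maximum at $v$, so its remaining edges are descending at vertices below $v$.
  Running through the vertices in increasing order of $\varphi$ now gives the required order.
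\end{proof}

\subsection{The affine pieces}

\begin{lemma}
  \label{lem:Slice}
  Assume (a) and (b). Let $E\subset F$ be faces of $\sigma$ of dimensions two and three, let $a\in\cA$ lie in the relative interior of $E$, and let
  $\cA\cap F\subset\cB\subset\cA$. Then
  \[
    Z=V_{\cA}\cap\Aff^{\cB}\cap\{x_a\neq 0\}
  \]
  is cut out in $\Aff^{\cB}\cap\{x_a\neq 0\}$ by $|\cB|-3$ equations.
\end{lemma}

\begin{proof}
  Put $\cC=\cB\setminus E$. The projection to $\Aff^{\cA\cap E}$ maps $Z$ into
  \[
    V_{\cA\cap E}\cap\{x_a\neq 0\}=O_E=\Spec k[M_E].
  \]
  So $Z$ lies in $O_E\times\Aff^{\cC}$. By Lemma \ref{lem:Surface} this product is cut out in $\Aff^{\cB}\cap\{x_a\neq0\}$ by $|\cA\cap E|-2$ equations.
  It remains to cut out $Z$ in $O_E\times\Aff^{\cC}$ by $|\cC|-1$ equations.

  Choose a retraction $\pi\colon M\to M_E$ and use $y_b=x_b\,\chi^{-\pi(b)}$, $b\in\cC$, as fiber coordinates on $O_E\times\Aff^{\cC}$.
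  Through $\pi$, the group $\Hom(M_E,k^*)$ becomes a subtorus of $\Hom(M,k^*)$. It preserves $Z$, acts transitively on $O_E$, and fixes all $y_b$.
  In the new coordinates we thus have
  \[
    Z=O_E\times Z',
  \]
  where $Z'\subset\Aff^{\cC}$ is the fiber over the neutral element of $O_E$. Let $w\colon M\to\ZZ$ be a linear form which vanishes on $E$ and is positive on
  $\sigma\setminus E$. The corresponding one-parameter subgroup preserves $Z'$. Hence $Z'$ is a weighted cone in which $y_b$ has weight $w(b)$.

  For $b\in\cC\cap F$ let $n_b\geq 1$ be the class of $b$ in $M_F/M_E\cong\ZZ$. Since $V_{\cA\cap F}\subset\Aff^{\cB}$, the set $Z'$ contains the curve
  \[
    y_b=\tau^{n_b}\quad(b\in\cC\cap F),\qquad y_b=0\quad(b\in\cC\setminus F),\qquad \tau\in k.
  \]
  By (b) there is an element $b_0$ with $n_{b_0}=1$. Replace $y_b$ by $y_b-y_{b_0}^{n_b}$ for all other $b\in\cC\cap F$. This change of coordinates respects the weights,
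  since $w(b)=n_b\,w(b_0)$, and it turns the curve into the $y_{b_0}$-axis. Lemma \ref{lem:Axis} now provides $|\cC|-1$ equations for $Z'$.
\end{proof}

\subsection{Proof of Proposition \ref{prp:Toric}}

Apply Lemma \ref{lem:Edges} to a compact cross section $Q$ of $\sigma$. Let $E_1,\dots,E_t$ be the two-dimensional faces of $\sigma$ over the edges $e_1,\dots,e_t$.
By (a) we can choose $a_j\in\cA$ in the relative interior of $E_j$. A face of $\sigma$ contains $a_j$ if and only if it contains $E_j$. For $0\leq j\leq t$ put
\[
  \cB_j=\cA\setminus\{a_{j+1},\dots,a_t\},\qquad V_j=V_{\cA}\cap\Aff^{\cB_j}.
\]
We show by induction that $V_j$ is cut out in $\Aff^{\cB_j}$ by $|\cB_j|-2$ equations. The proposition is the case $j=t$.

By (\ref{eqn:CoordinateSections}), the orbits in $V_0$ belong to those faces of $Q$ which have all their edges in $T$. A face of $Q$ of dimension at least two contains a cycle of edges,
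so only the edges of $T$ and their faces occur. In view of (a), the set $V_0$ is therefore a tree of toric surfaces in a coordinate subspace of $\Aff^{\cB_0}$.
The equations from Proposition \ref{prp:Tree}, together with the coordinates which vanish on this subspace, are $|\cB_0|-2$ equations for $V_0$.

Let $j\geq 1$. The section of $V_j$ by the hyperplane $\{x_{a_j}=0\}$ is $V_{j-1}$, and by induction it is cut out in this hyperplane by $s=|\cB_j|-3$ equations.
Lemma \ref{lem:Edges} provides a three-dimensional face $F\supset E_j$ of $\sigma$ which contains none of $E_{j+1},\dots,E_t$. This means that $\cA\cap F\subset\cB_j$.
By Lemma \ref{lem:Slice}, the complement $V_j\cap\{x_{a_j}\neq 0\}$ is also cut out by $s$ equations. Lemma \ref{lem:Extension} now gives $s+1=|\cB_j|-2$ equations for $V_j$.
If $V_{\cA}$ is a cone, then so are all $V_j$, and every step produces homogeneous equations. \qed

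\begin{example}
  Consider $v_3(\PP^2)\subset\PP^9$, whose coordinates are the cubic monomials in $u_0,u_1,u_2$. Here $Q$ is a triangle and $t=1$.
  The hyperplane $H$ belonging to $u_1^2u_2$ meets the surface in two twisted cubics with one common point. This curve is cut out in $H$ by seven equations:
  two for each cubic, the product of the coordinates $u_1^3$ and $u_2^3$, and the two coordinates $u_1u_2^2$ and $u_0u_1u_2$.
  The complement $\{u_1u_2\neq 0\}$ is also cut out by seven equations. Formula (\ref{eqn:NewEquations}) combines these into eight equations for the surface.
\end{example}

\section{Equations of Schubert varieties}

Let $G$ be a simply connected semisimple group with maximal torus $T$, Borel subgroup $B\supset T$, and reduced parabolic subgroup $P\supset B$.
Let $L$ be an ample line bundle on $G/P$. It defines an equivariant closed embedding of $G/P$ into the space of lines in $H^0(G/P,L)^\vee$.
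We use the following facts, which hold in every characteristic, see \cite[Chapters 2 and 3]{BK05}.

\begin{itemize}
  \item There are finitely many $B$-orbits $C_w$ in $G/P$, the Schubert cells. Each contains one $T$-fixed point $p_w$ and is $T$-equivariantly isomorphic to a
    $T$-module whose weights are positive roots.
  \item The torus acts on the line $p_w$ with the weight $w\lambda$, where $\lambda$ is the weight of the $B$-fixed point $p_1$. These weights are pairwise distinct.
  \item The closures of the one-dimensional cells are smooth rational curves $X_\alpha$ through $p_1$. They are indexed by the simple roots $\alpha$ with
    $d_\alpha=\langle\lambda,\alpha^\vee\rangle>0$, and $L$ has degree $d_\alpha$ on $X_\alpha$. Every Schubert variety of positive dimension contains one of them.
  \item The restriction $H^0(G/P,L)\to H^0(X_\alpha,L)$ is surjective.
\end{itemize}

\begin{proposition}
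  \label{prp:Schubert}
  Let $X\subset G/P$ be a Schubert variety of positive dimension, possibly $G/P$ itself. Let $V$ be the cone over $X$ and $W$ its linear span.
  Then $V$ is cut out in $W$ by $\dim W-2$ homogeneous equations.
\end{proposition}

\subsection{The span of the Schubert curves}

Let $W_0\subset W$ be the span of the cones over the curves $X_\alpha\subset X$. This subspace is $B$-stable.

\begin{lemma}
  \label{lem:Curves}
  The set $V\cap W_0$ is the cone over the union of the curves $X_\alpha\subset X$. It is cut out in $W_0$ by $\dim W_0-2$ homogeneous equations.
\end{lemma}

\begin{proof}
  By the surjectivity of restriction, $X_\alpha$ is a rational normal curve in its span. This span has the weights $\lambda-j\alpha$ for $0\leq j\leq d_\alpha$, each with
  multiplicity one. For different $\alpha$ the only common weight is $\lambda$, and it belongs to the common point $p_1$.
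  In a suitable basis of weight vectors of $W_0$, the cone over the union of the $X_\alpha$ is therefore a tree of toric surfaces. The tree is a star with center $p_1$.

  The intersection $X\cap\PP(W_0)$ is $B$-stable and hence a union of cells. If $C_w$ is one of them, then $w\lambda=\lambda-j\alpha$ for some $X_\alpha\subset X$.
  The weights $w\lambda$ and $\lambda$ have the same length for an inner product which is invariant under the Weyl group. This forces $j=0$ or $j=d_\alpha$,
  so that $C_w\subset X_\alpha$. This proves the first assertion, and the second follows from Proposition \ref{prp:Tree}.
\end{proof}

\subsection{Proof of Proposition \ref{prp:Schubert}}

By the Lie--Kolchin theorem there is a flag of $B$-stable subspaces
\[
  W_0\subset W_1\subset\dots\subset W_t=W,\qquad \dim W_j/W_{j-1}=1.
\]
We show by induction that $V\cap W_j$ is cut out in $W_j$ by $\dim W_j-2$ homogeneous equations. For $j=0$ this is Lemma \ref{lem:Curves}.

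Let $j\geq 1$, let $x$ be a linear form on $W_j$ with kernel $W_{j-1}$, and put $s=\dim W_{j-1}-2$. The affine space
\[
  A=\{x=1\}\cong\PP(W_j)\setminus\PP(W_{j-1})
\]
has dimension $s+2$. Its closed subset $X\cap A$ is $B$-stable and hence a union of cells. For each such cell $C_w$, the weight $w\lambda$ is the weight of $W_j/W_{j-1}$.
So there is at most one of them. If there is none, we extend the $s$ equations for $V\cap W_{j-1}$ to $W_j$ and add the equation $x$.

Otherwise $X\cap A=C_w$. We have $\dim C_w\geq 2$, because the cells of $X$ of smaller dimension lie in $\PP(W_0)$. Taking $p_w$ as the origin turns $A$ into a $T$-module.
Choose a $T$-equivariant linear projection of $A$ onto the tangent space $T_{p_w}C_w$, and let
\[
  \psi\colon C_w\to T_{p_w}C_w
\]
be its restriction. The weights on both sides are positive roots. A suitable one-parameter subgroup of $T$ therefore gives both coordinate rings the structure of positively graded polynomial rings.
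The map $\psi^*$ is graded and induces an isomorphism of the cotangent spaces at the origin. By the graded Nakayama lemma it is surjective, and hence bijective.
Thus $C_w$ is the graph of a morphism from $T_{p_w}C_w$ to the kernel of the projection. In particular, it is cut out in $A$ by
\[
  \dim A-\dim C_w\leq s
\]
equations. Lemma \ref{lem:Extension} now gives $s+1=\dim W_j-2$ homogeneous equations for $V\cap W_j$. \qed

\section{Consequences for the arithmetic rank}
\label{sec:Implications}

\subsection{Proof of Theorem \ref{thm:Main}}

In case (i) the equations are provided by Proposition \ref{prp:Schubert}.

In case (ii) the cone over $X$ is $V_{\cA}$, where $M=\ZZ^n\times\ZZ$ and $\cA=(Q\cap\ZZ^n)\times\{1\}$ for a lattice polytope $Q\subset\RR^n$.
We check the hypotheses of Proposition \ref{prp:Toric}. The lattice points on an edge of $Q$ form the Hilbert basis of the cone over this edge. Their number exceeds the degree of the corresponding
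invariant curve by one, so it is at least three. This is (a). For (b), take a primitive segment on an edge of a two-dimensional face of $Q$. Among the lattice triangles in this face
which have the segment as a side, choose one of least area. It contains no lattice points other than its vertices and is therefore unimodular by Pick's theorem.
Its third vertex is the element required in (b).

For the lower bound let $V$ be the cone over $X$ in either case. Then $V^\circ$ is the complement of the zero section in $\OO_X(-1)$.
With coefficients in $\ZZ/\ell$, its Gysin sequence contains
\begin{equation}
  H^1(V^\circ)\to H^0(X)\overset{c_1}{\longrightarrow}H^2(X)\to H^2(V^\circ).
  \label{eqn:Gysin}
\end{equation}
If $\OO_X(1)$ is an $\ell$-th power, the middle map is zero and so $H^1(V^\circ)\neq 0$. Lemma \ref{lem:Link} gives $\ara X\geq N-2$. \qed

\medskip
The same sequence proves (\ref{eqn:PrimitiveRange}). For a flag variety the dimension of $H^2(X)$ is the Picard number. If it is at least two, then (\ref{eqn:Gysin}) shows that
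$H^2(V^\circ)\neq 0$, and Lemma \ref{lem:Link} gives $\ara X\geq N-3$.

\subsection{Proof of Corollary \ref{cor:Veronese}}

If $d$ is not a power of $\chr k$, it has a prime divisor $\ell\neq\chr k$, and Theorem \ref{thm:Main} applies. In the other case we use the known equations from \cite{Gat84} and \cite{Bar05}.
Let $z_i$ be the coordinate belonging to $u_i^d$, and let $x_a$ run through the coordinates belonging to the other monomials $u^a$ of degree $d$. The $N-n-1$ binomials
\[
  x_a^d-z_0^{a_0}\cdots z_n^{a_n}
\]
cut out the Veronese variety, because $d$-th roots in $k$ are unique. By (\ref{eqn:GeneralBounds}) no smaller number suffices. \qed

\subsection{Proof of Theorem \ref{thm:Quotient}}

The group $\mu_d$ acts diagonally on suitable coordinates $u_1,\dots,u_n$, with weights $w_1,\dots,w_n$. These are prime to $d$ because the action is free outside the origin.
We have $V=V_{\cA}$, where
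\[
  M=\Big\{m\in\ZZ^n:\sum_i w_im_i\equiv 0 \bmod d\Big\},
\]
$\sigma$ is the positive orthant, and $\cA$ is the Hilbert basis of $M\cap\sigma$.

The intersection of $\cA$ with a face is the Hilbert basis of that face. The two-dimensional face belonging to $u_i$ and $u_j$ has the outer generators $u_i^d$ and $u_j^d$.
It also contains an invariant monomial $u_iu_j^c$ with $0<c<d$, which is not a product of these. This proves condition (a) of Proposition \ref{prp:Toric}.
For (b), take an element of $M_F$ which maps to the generator of $M_F/M_E\cong\ZZ$ on the side of $F$. After adding a large multiple of a lattice point in the relative interior of $E$, it lies in $F$.
It is then a sum of elements of $\cA\cap F$. Their classes in $M_F/M_E$ are non-negative and add up to $1$, so one of them is a generator.
Proposition \ref{prp:Toric} therefore provides $N-2$ equations for $V$.

The quotient map $\Aff^n\setminus\{0\}\to V^\circ$ is a connected \'etale covering with group $\mu_d$. Hence $H^1(V^\circ,\ZZ/\ell)\neq 0$ for every prime divisor $\ell$ of $d$.
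By Lemma \ref{lem:Link}, at least $N-2$ equations are necessary. \qed

\end{document}
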